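\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[scale=0.8]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{ThmA}{Theorem A}
\newtheorem*{ThmB}{Theorem B}
\newtheorem*{ThmC}{Theorem C}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\W}{\mathcal W}
\newcommand{\Z}{\mathcal Z}
\newcommand{\Zo}{{\mathcal Z_0}}
\newcommand{\Oi}{{\mathcal O_\infty}}
\newcommand{\K}{\mathcal K}
\newcommand{\M}{\mathcal M}
\newcommand{\T}{\mathrm T}
\newcommand{\U}{\mathrm U}
\newcommand{\KK}{\mathrm{KK}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ot}{\otimes}

\title[Classification without simplicity]{The classification of nuclear $\Z_0$-stable C*-algebras, and of $\Z$-stable ones with KK-contractible ideals}
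\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Separable nuclear C*-algebras that absorb the stably projectionless algebra $\Zo$ are classified by their scaled trace cones and ideal-related KK-theory. Neither simplicity nor the UCT is assumed. A separable nuclear $\Z$-stable C*-algebra stably absorbs the Razak--Jacelon algebra exactly when all of its ideals are KK-contractible, and this removes simplicity from the Elliott--Niu classification theorem. We also extend Schafhauser's KK-rigidity theorem to all separable nuclear $\Z$-stable C*-algebras. An example shows that $\Zo$ cannot be replaced by $\Z$ in the classification.
\end{abstract}

\maketitle

\section{Introduction}

Elliott and Niu \cite{EN} proved that a simple separable KK-contractible C*-algebra with finite nuclear dimension and non-zero traces is determined by its scaled cone of traces (see also \cite{EGLN}). A recent preprint of OpenAI \cite{OA1}, answering a question of Robert \cite[Problem LXVIII]{STW}, shows that the trace cone of any separable nuclear $A$ determines $A\ot\W\ot\K$, where $\W$ is the Razak--Jacelon algebra. That theorem does not identify the algebras of this form, and it does not reach algebras with non-zero K-theory. This paper addresses both points.

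Let $\Zo$ be the simple monotracial stably projectionless algebra of \cite{GL}, which is KK-equivalent to $\mathbb C$.

\begin{ThmA}[Theorem \ref{clas-Z0}]
Let $A$ and $B$ be separable nuclear C*-algebras. Then $A\ot\Zo\cong B\ot\Zo$ if and only if there is an isomorphism $(\T B,\Sigma B)\to(\T A,\Sigma A)$ such that, with the induced identification $X=\mathrm{Prim}\,A=\mathrm{Prim}\,B$, the algebras $A$ and $B$ are $\KK(X)$-equivalent. Omitting $\Sigma$ gives the classification up to stable isomorphism.
\end{ThmA}

Here $\T A$ is the topological cone of all lower semicontinuous $[0,\infty]$-valued traces, $\Sigma A$ is the set of those of norm at most one, and $\KK(X)$ is Kirchberg's ideal-related KK-theory. Theorem A has as special cases the theorem of \cite{OA1} and Kirchberg's stable classification of $\Oi$-stable algebras \cite{Ki,Ga3}, both of which are used in the proof. For simple algebras with the UCT it is due to Gong and Lin \cite{GL}. For simple algebras without the UCT, the closest result we know is that of Castillejos, Debets and Szab\'o \cite{CDS}, which assumes a trace-preserving homotopy equivalence.

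In the KK-contractible case the tensor factor is not needed.

\begin{ThmB}[Theorem \ref{clas-W}]
A separable nuclear $\Z$-stable C*-algebra $A$ is stably isomorphic to $A\ot\W$ if and only if every ideal of $A$ is KK-contractible. Such algebras are classified up to stable isomorphism by $\T A$. The unital ones are classified up to isomorphism by $\T A$, and those with no non-zero unital quotient by $(\T A,\Sigma A)$.
\end{ThmB}

In this class, ``nuclear and $\Z$-stable'' is equivalent to ``of finite nuclear dimension'' (Remark \ref{rem-dim}). So the simple case of Theorem B is the classification in \cite{EN}.

For general $\Z$-stable algebras, an isomorphism of invariants suffices if it comes from a homomorphism.

\begin{ThmC}[Theorem \ref{rigid}]
Let $\phi\colon A\to B$ be a homomorphism of separable nuclear C*-algebras which induces an isomorphism $\T B\to\T A$, and a KK-equivalence $\phi^{-1}(J)\to J$ for each ideal $J$ of $B$. Then $\phi\ot\id_{\Z\ot\K}$ is approximately unitarily equivalent to an isomorphism. If $\phi$ is non-degenerate, so is $\phi\ot\id_\Z$.
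\end{ThmC}

The simple unital case is Schafhauser's theorem \cite{Sc}, and a non-unital version was asked for in \cite{CDS}. One would like to classify all separable nuclear $\Z$-stable algebras by ideal-related KK-theory, traces, and the pairings of traces with $\mathrm K_0$. Proposition \ref{example} shows that this is impossible, even when all subquotients satisfy the UCT.

All three theorems rest on a reduction theorem which needs no nuclearity (Theorem \ref{reduction}): a homomorphism becomes approximately invertible after tensoring with $\Z\ot\K$ as soon as it does so after tensoring with $\W\ot\K$ and with $\Oi\ot\K$. To prove it, we show that approximate invertibility passes to extensions after tensoring with $\Z$ (Section \ref{s-approx}), and that a certain unital extension of $\Oi$ by $\W$ embeds in $\Z$ (Section \ref{s-red}). Section \ref{s-exist} constructs the homomorphism needed for Theorem A, and Section \ref{s-scale} removes the stabilization. The preprint \cite{OA1} enters only through Theorem \ref{W-thm}. The reduction theorem, the first assertion of Theorem B, and the simple cases of all three theorems are independent of it.

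\section{The invariant and the model algebras}

Ideals are closed and two-sided, tensor products are minimal, $\K$ denotes the compact operators, and $Q$ the universal UHF algebra. Let $B^\dagger$ be $B$ with a new unit adjoined, and $\U(1+B)$ the group of unitaries in $1+B$. A homomorphism $A\to B$ is \emph{non-degenerate} if its image contains an approximate unit of $B$.

For homomorphisms $\phi,\psi\colon A\to B$ of separable algebras, write $\phi\approx\psi$ if $\mathrm{Ad}(u_n)\circ\phi\to\psi$ pointwise for some $u_n\in\U(1+B)$. If $B$ is stable, the unitary group of $\M(B)$ is connected, so $\U(1+B)$ is strictly dense in it and multiplier unitaries define the same relation. In that case approximate Murray--von Neumann equivalence does too \cite[Proposition 3.13]{Ga1}.

The cone $\T A$ carries the topology of \cite{ERS}. For $E=\Z,Q,\W,\Zo$, tensoring with the tracial state of $E$ identifies $(\T A,\Sigma A)$ with $(\T(A\ot E),\Sigma(A\ot E))$. Similarly $\T A=\T(A\ot\K)$. The additive idempotents of $\T A$ are the traces which are $0$ on an ideal and $\infty$ off it. Hence an isomorphism $\gamma\colon\T B\to\T A$ of topological cones identifies the ideal lattices, and for separable algebras the primitive ideal spaces.

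By an \emph{algebra over $X$} we mean a separable nuclear C*-algebra $A$ with a homeomorphism $\mathrm{Prim}\,A\cong X$ (these are tight, in the language of \cite{Ga3}). Its ideals are written $A(U)$, for $U\subset X$ open. A homomorphism $\phi\colon A\to B$ of such algebras is \emph{$X$-full} if $\phi^{-1}(B(U))=A(U)$ for all $U$. Both notions are preserved by tensoring with a simple separable nuclear algebra. A homomorphism inducing a cone isomorphism $\gamma$ is $X$-full for the identification given by $\gamma$.

The algebras $\W$ \cite{Ra,Ja} and $\Zo$ are $\Z$-stable and satisfy the UCT, and $\W$ is KK-contractible. One has $\W\ot\W\cong\W\ot\Zo\cong\W$ \cite{EGLN} and $\Zo\ot\Zo\cong\Zo$ \cite[Corollary 13.4]{GL}.

\begin{lem}\label{models}
\begin{enumerate}
\item There are trace-preserving homomorphisms $i\colon\Zo\to\W$ and $j\colon\W\to\Zo$. Every trace-preserving endomorphism of $\W$ is $\approx\id_\W$.
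\item For $k\in\mathbb Z$ and $t>0$ there is a homomorphism $s(k,t)\colon\Zo\to\Zo\ot\K$, unique up to $\approx$, which multiplies $\mathrm K_0$ by $k$ and the trace by $t$. In particular $s(1,1)$ is the corner embedding, and
$$s(k,t)\oplus s(k',t')\approx s(k+k',t+t'),\qquad s(0,t)\approx s(1,t)\circ j\circ i.$$
\item Up to $\approx$, the map $\id_\W\ot s(k,t)$ is independent of $k$, and $\id_\Oi\ot s(k,t)$ is independent of $t$.
\end{enumerate}
\end{lem}

\begin{proof}
By \cite[Theorem 1.0.1]{Ro1}, homomorphisms from $\W$ or $\Zo$ to an algebra of stable rank one correspond, up to $\approx$, to morphisms of $\mathrm{Cu}^\sim$ that respect the scale. Here $\mathrm{Cu}^\sim(\Zo)=\mathbb Z\sqcup(-\infty,\infty]$ and $\mathrm{Cu}^\sim(\W)=\{0\}\sqcup(-\infty,\infty]$. The two parts record $\mathrm K_0$ and the trace, and the pairing is zero (see \cite[Section 1.3]{CDS}). This gives (1), (2), and the first half of (3). The second half is the Kirchberg--Phillips uniqueness theorem \cite[Theorem B]{Ga3}, since $\KK(\Zo,\Zo)=\mathbb Z$.
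\end{proof}

We shall use the following two classification theorems.

\begin{thm}[\cite{OA1}]\label{W-thm}
Let $A,B$ be separable and nuclear, and let $\gamma\colon\T B\to\T A$ be an isomorphism of topological cones. Then $\gamma$ is induced by an isomorphism $A\ot\W\ot\K\to B\ot\W\ot\K$. Any two homomorphisms between these algebras which induce $\gamma$ are approximately unitarily equivalent.
\end{thm}

The first assertion is the main theorem of \cite{OA1}. The second is its norm uniqueness theorem, in the case of point models. For simple algebras both follow from \cite{EGLN,CE,Ro1}, or from \cite{Ga3} in the traceless case.

\begin{thm}\label{O-thm}
Let $A,B$ be algebras over $X$.
\begin{enumerate}
\item \textup{(\cite{DM}, with the identification $\mathrm E(X)=\KK(X)$ of \cite{Ga2}.)} An element of $\KK(X;A,B)$ is invertible if its image in $\KK(A(U),B(U))$ is invertible for every open $U$.
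\item \textup{(\cite{Ki}; \cite[Theorems F and G]{Ga3}.)} Suppose $A$ and $B$ are stable and $\Oi$-stable. Then every invertible element of $\KK(X;A,B)$ is the class of an $X$-full isomorphism, and $X$-full homomorphisms $A\to B$ with the same class are approximately unitarily equivalent.
\end{enumerate}
\end{thm}

\section{Approximate isomorphisms}\label{s-approx}

In this section $A,B,I,J$ are separable but need not be nuclear. Write $B_\infty=\ell^\infty(B)/c_0(B)$.

\begin{defn}
A homomorphism $\phi\colon A\to B$ is an \emph{approximate isomorphism} if $\phi\approx\Phi$ for some isomorphism $\Phi$. For a separable nuclear $E$, it is an \emph{$E$-equivalence} if $\phi\ot\id_{E\ot\K}$ is an approximate isomorphism.
\end{defn}

If two of $\phi$, $\psi$, $\psi\circ\phi$ are approximate isomorphisms, so is the third. Approximate isomorphisms are injective, and are preserved by tensoring with a separable algebra that is unital or stable. By Lemma \ref{models}(1), a trace-preserving homomorphism between any two of $\W,\Zo,\Z$ is a $\W$-equivalence.

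\begin{lem}\label{criterion}
For an inclusion $A\subset B$ the following are equivalent.
\begin{enumerate}
\item It is an approximate isomorphism.
\item For all separable sets $S\subset A_\infty$ and $T\subset B_\infty$, there is $u\in\U(1+B_\infty)$ commuting with $S$ such that $u^*Tu\subset A_\infty$.
\item Condition \textup{(2)} holds for $S=A$ and $T=B$.
\end{enumerate}
\end{lem}

\begin{proof}
Suppose $\Phi=\lim\mathrm{Ad}(u_n)|_A$ is an isomorphism onto $B$, and let $\mathcal F\subset A$ and $\mathcal G\subset B$ be finite. If $n$ is large and $m\geq n$, then $w=u_n^*u_m$ almost commutes with $\mathcal F$. With $n$ fixed and $m\to\infty$, one has $w^*bw\to\Phi^{-1}(u_nbu_n^*)\in A$ for $b\in\mathcal G$. Applying this in each coordinate, to representatives of dense sequences in $S$ and $T$, gives (2). Clearly (2) implies (3). That (3) implies (1) is the one-sided intertwining argument \cite[Proposition 2.3.5]{Rb}.
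\end{proof}

\begin{lem}\label{push}
Let $A\subset B$, and let $E$ be a unital C*-algebra with a unital homomorphism to $\Z$. Suppose some $u\in\U(1+(B\ot E)_\infty)$ commutes with $A\ot1$ and satisfies $u^*(B\ot1)u\subset(A\ot E)_\infty$. Then $A\ot\Z\subset B\ot\Z$ is an approximate isomorphism.
\end{lem}

\begin{proof}
Applying the homomorphism, we may assume $E=\Z$. Write $\Z\cong\Z^{\ot\infty}$, and place the $\Z$-leg of $u$ in the $(k+1)$st factor. The resulting unitary commutes with $A\ot\Z^{\ot k}$ and conjugates $B\ot\Z^{\ot k}$ into $(A\ot\Z^{\ot\infty})_\infty$. A diagonal argument over $k$ gives Lemma \ref{criterion}(3).
\end{proof}

The next lemma is the main observation of this section: the unitary in Lemma \ref{criterion} can be chosen to be a commutator.

\begin{lem}\label{path}
Let $I\subset J$ be an approximate isomorphism. Let $S=S^*\subset I_\infty$ and $T\subset J_\infty$ be separable, and put $N=J_\infty\cap S'$. Then there is $u\in\U(1+N)$ such that $u^*Tu\subset I_\infty$, and such that $u\ot1$ is connected to $1$ by a norm-continuous path in $\U(1+N\ot\Z)$.
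\end{lem}

\begin{proof}
By Lemma \ref{criterion}, choose $v\in\U(1+N)$ with $v^*Tv\subset I_\infty$, and then $w\in\U(1+N)$ with $w^*(v-1)w\in I_\infty$. Put $u=vw^*v^*w$. Then
$$u^*Tu=(w^*vw)(v^*Tv)(w^*vw)^*\subset I_\infty,$$
and $[u]=0$ in $\mathrm K_1(N^\dagger)$. The tensor product of a unital C*-algebra with $\Z$ is $\mathrm K_1$-injective (\cite{Ji}; see also \cite{CGSTW}). So there is a path of unitaries $u_t\in N^\dagger\ot\Z$ from $1$ to $u\ot1$. Replace $u_t$ by $u_t(1\ot\pi(u_t))^*$, where $\pi\colon N^\dagger\ot\Z\to\Z$ is the quotient map.
\end{proof}

\begin{lem}\label{cut}
Let $I\subset J\subset B$, where $I\subset J$ is an approximate isomorphism, and let $e\in I_\infty$ be a positive contraction. Let $S=S^*\subset B_\infty$ and $T\subset J_\infty$ be separable sets such that
$$es=se\in I_\infty,\quad s\in S,\qquad\text{and}\qquad eb=be=b,\quad b\in T.$$
Then there is $V\in\U(1+\overline{eJ_\infty e}\ot\Z)$ commuting with $S\ot1$ such that $V^*(T\ot1)V\subset I_\infty\ot1$.
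\end{lem}

\begin{proof}
Apply Lemma \ref{path} to $\{e\}\cup eS$ and $T$, obtaining $N$, $u$, and a path $(u_t)_{t\in[0,1]}$ from $1$ to $u\ot1$. As $N$ commutes with $e$, there is a homomorphism
$$\mu\colon\mathrm C_0(0,1]\ot N\to\overline{eJ_\infty e},\qquad f\ot x\mapsto f(e)x.$$
Its image commutes with $S$, because $s(ex)=(es)x=x(es)=(ex)s$ for $s\in S$ and $x\in N$. The function $y(t)=u_t-1$ belongs to $\mathrm C_0(0,1]\ot N\ot\Z$. Thus $V=1+(\mu\ot\id)(y)$ is a unitary commuting with $S\ot1$.

For $b\in T$ one has $b\mu(f\ot x)=f(1)bx$ and $\mu(f\ot x)b=f(1)xb$. Hence $(b\ot1)V=bu\ot1$ and $V^*(b\ot1)=u^*b\ot1$. It follows that $V^*(b\ot1)V=u^*bu\ot1\in I_\infty\ot1$.
\end{proof}

Below, elements of $B_\infty\ot\Z$ are also regarded as elements of $(B\ot\Z)_\infty$, through the natural homomorphism. The two-step scheme of the next proof follows the proof by Toms and Winter \cite[Section 4]{TW} that absorption of a strongly self-absorbing algebra passes to extensions.

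\begin{prop}\label{five}
Let $A\subset B$, let $J$ be an ideal of $B$, and put $I=A\cap J$. Suppose that $I\subset J$ is non-degenerate, and that $I\subset J$ and $A/I\subset B/J$ are approximate isomorphisms. Then $A\ot\Z\subset B\ot\Z$ is an approximate isomorphism.
\end{prop}

\begin{proof}
First, the map $B_\infty\cap A'\to(B/J)_\infty\cap(A/I)'$ is surjective. Indeed, if $x\in B_\infty$ lifts an element of the right side, then $[x,A]$ is a separable subset of $J_\infty$. A quasicentral approximate unit of $J$ provides a positive contraction $f\in J_\infty\cap A'$ acting as a unit on this set. Then $(1-f)x$ is a lift commuting with $A$.

Apply Lemma \ref{path} to $A/I\subset B/J$, with $S=A/I$ and $T=B/J$, and let $u$ be the resulting unitary. Since $u\ot1$ is connected to $1$, it lifts to some $U\in\U(1+(B_\infty\cap A')\ot\Z)$. Write $A_1=A\ot\Z$, and similarly $B_1,I_1,J_1$. Then $U$ commutes with $A\ot1$, and for a dense sequence $(b_k)$ in $B$,
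$$U^*(b_k\ot1)U=s_k+t_k\quad\text{with}\quad s_k\in(A_1)_\infty,\ t_k\in(J_1)_\infty.$$

Now let $S$ be the C*-algebra generated by $A\ot1$ and the $s_k$, and let $T=\{t_1,t_2,\dots\}$. The ideal $I_1$ has an approximate unit which is quasicentral for $A_1$, and this is also an approximate unit of $J_1$. Choosing one of its terms in each coordinate gives a positive contraction $e\in(I_1)_\infty$ which commutes with $S$ and acts as a unit on $T$. Note that $eS\subset(I_1)_\infty$. Let $V$ be given by Lemma \ref{cut}, applied to $I_1\subset J_1\subset B_1$. Then $(U\ot1)V$ commutes with $A\ot1\ot1$, and conjugates $b_k\ot1\ot1$ to
$$s_k\ot1+V^*(t_k\ot1)V\in(A\ot\Z\ot\Z)_\infty.$$
Apply Lemma \ref{push} with $E=\Z\ot\Z$.
\end{proof}

\begin{lem}\label{hered}
\begin{enumerate}
\item If $A\subset B$ is full and hereditary, then $A\ot\K\subset B\ot\K$ is an approximate isomorphism.
\item If $A\subset B$ is non-degenerate and $A\ot\K\subset B\ot\K$ is an approximate isomorphism, then so is $A\ot\Z\subset B\ot\Z$.
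\end{enumerate}
\end{lem}

\begin{proof}
(1) By Brown's theorem \cite{Br}, there is a unitary $v\colon\overline{AB}\ot\K\to B\ot\K$ of Hilbert $B\ot\K$-modules. It gives an isomorphism $\mathrm{Ad}(v)\colon A\ot\K\to B\ot\K$. If $(e_n)$ is an approximate unit of $A\ot\K$, the elements $ve_n\in B\ot\K$ implement an approximate Murray--von Neumann equivalence between $\mathrm{Ad}(v)$ and the inclusion. As the codomain is stable, this suffices.

(2) Choose a positive contraction $e\in(A\ot e_{11})_\infty$ acting as a unit on $B\ot e_{11}$. Apply Lemma \ref{cut} to $A\ot\K\subset B\ot\K$, with $S=A\ot e_{11}$ and $T=B\ot e_{11}$. The resulting unitary lies in $1+(B\ot e_{11})_\infty\ot\Z$, so Lemma \ref{push} applies.
\end{proof}

\section{A reduction theorem}\label{s-red}

\begin{lem}\label{D}
There are a unital extension $0\to\W\to D\to\Oi\to0$ and a unital embedding $\iota\colon D\to\Z$ whose restriction to $\W$ is trace-preserving.
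\end{lem}

\begin{proof}
Since $\W$ has continuous scale, $\M(\W)/\W$ is simple and purely infinite (\cite{Lin}; see \cite{LN} for a study of extensions by $\W$). It therefore contains $\Oi$ unitally. Let $D\subset\M(\W)$ be the preimage. It is unital, separable and nuclear, and it satisfies the UCT. As $\mathrm K_*(\W)=0$, the unit map $\mathbb C\to D$ is an isomorphism on K-theory.

The tracial state of $\W$ extends canonically to a tracial state $\tau$ of $D$, which is faithful because $\W$ is essential. If $\sigma$ is any tracial state of $D$, then $\sigma|_\W=c\tau|_\W$ for some $c\geq0$. The difference $\sigma-c\tau$ is a positive trace which factors through $\Oi$, so it is zero. Thus $\sigma=\tau$.

It follows that $\mathbb C\to D$ is an isomorphism on the total invariant of \cite{CGSTW}. (For K-theory with coefficients and for Hausdorffized algebraic $\mathrm K_1$, apply the five lemma to the Bockstein and Thomsen sequences.) Compose its inverse with the morphism induced by $\mathbb C\to\Z$. This gives a morphism from the total invariant of $D$ to that of $\Z$ under which traces pull back to faithful traces. By \cite[Theorem B]{CGSTW}, every such morphism, from a unital separable nuclear UCT algebra to a unital simple separable nuclear $\Z$-stable algebra, is induced by a unital embedding.
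\end{proof}

\begin{thm}\label{reduction}
A homomorphism $\phi\colon A\to B$ of separable C*-algebras is a $\Z$-equivalence if and only if it is both a $\W$-equivalence and an $\Oi$-equivalence. In that case, if $\phi$ is non-degenerate, then $\phi\ot\id_\Z$ is an approximate isomorphism.
\end{thm}

\begin{proof}
Necessity holds because $\W$ and $\Oi$ are $\Z$-stable.

For sufficiency, note that $\phi$ is injective and that $\phi(A)$ lies in no proper ideal, since $\phi\ot\id_{\Oi\ot\K}$ is an approximate isomorphism. By Lemma \ref{hered}(1), we may replace $B$ by the hereditary subalgebra generated by $\phi(A)$. After tensoring with $\K$, we then have a non-degenerate inclusion $A\subset B$ for which
$$A\ot\W\subset B\ot\W\qquad\text{and}\qquad A\ot\Oi\subset B\ot\Oi$$
are approximate isomorphisms.

Let $D$ be as in Lemma \ref{D}. Its extension is semisplit, so it stays exact on tensoring with $A$ or $B$. In particular $(A\ot D)\cap(B\ot\W)=A\ot\W$. By Proposition \ref{five}, with $J=B\ot\W$, the inclusion $A\ot D\ot\Z\subset B\ot D\ot\Z$ is an approximate isomorphism. The algebra $E=D\ot\Z$ maps unitally to $\Z\ot\Z\cong\Z$. Lemmas \ref{criterion} and \ref{push} now show that $A\ot\Z\subset B\ot\Z$ is an approximate isomorphism.

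For the last assertion, apply Lemma \ref{hered}(2) to $\phi\ot\id_\Z$ and use $\Z\ot\Z\cong\Z$.
\end{proof}

\section{An existence theorem}\label{s-exist}

Let $A,B$ be stable algebras over $X$, and let $\theta\colon A\to B$ be $X$-full. Put $\theta^\infty=\mathrm{diag}(\theta,\theta,\dots)\colon A\to\M(B\ot\K)$. Call a homomorphism $\rho\colon A\to\M(B\ot\K)$ a \emph{perturbation} of $\theta^\infty$ if $\rho-\theta^\infty$ maps $A(U)$ into $B(U)\ot\K$ for every $U$. Let $[\rho]\in\KK(X;A,B)$ denote the class of the Cuntz pair $(\rho,\theta^\infty)$.

By \cite[Theorem 11.14]{Ga3}, $\theta^\infty$ is $X$-nuclearly absorbing. The Cuntz pair picture and the stable uniqueness theorem for $\KK(X)$ therefore take the following form.

\begin{thm}[{\cite[Sections 11--13]{Ga3}}]\label{stable}
Every element of $\KK(X;A,B)$ is the class of a perturbation of $\theta^\infty$. If two perturbations $\rho,\sigma$ have the same class, then $\rho\oplus\theta^\infty$ and $\sigma\oplus\theta^\infty$ are approximately unitarily equivalent by unitaries in $1+\mathrm M_2(B\ot\K)$.
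\end{thm}

Maps into matrices over a stable algebra will be regarded as maps into the algebra itself, by means of isometries in $\M(\K)$. For completely positive contractions $f,g$ from a separable algebra $E$ to a separable stable algebra $F$, put
$$d(f,g)=\inf_{u\in\U(1+F)}\sum_k2^{-k}\|uf(x_k)u^*-g(x_k)\|,$$
where $(x_k)$ is dense in the unit ball of $E$. This pseudometric is complete, since a rapidly Cauchy sequence converges pointwise after unitary conjugation. Write $f_n\sim g_n$ if $d(f_n,g_n)\to0$. This relation is preserved by sums of two sequences, by precomposition with a fixed homomorphism, and by postcomposition with any sequence of homomorphisms. It is also preserved by tensoring with any sequence of homomorphisms between two fixed separable algebras, as one checks on elementary tensors.

For a perturbation $\rho$, let $\rho_n\colon A\to\mathrm M_n(B)$ be its compression to the first $n$ coordinates, and put $\rho^{(n)}=\rho_n\oplus\theta^{\oplus n}$.

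\begin{lem}\label{trunc}
The maps $\rho^{(n)}$ are asymptotically multiplicative, and $\rho^{(m)}\sim\rho^{(n)}\oplus\theta^{\oplus2(m-n)}$ for any sequence $m=m(n)>n$. If $[\rho]=[\sigma]$, then $\rho^{(n)}\sim\sigma^{(n)}$.
\end{lem}

\begin{proof}
Since $\rho(a)-\theta^\infty(a)\in B\ot\K$, one has
$$\|\rho(a)-\mathrm{diag}(\rho_n(a),\theta(a),\theta(a),\dots)\|\to0,\quad a\in A.$$
This gives the first two assertions. For the third, fix a finite set and a tolerance. The corresponding unitary from Theorem \ref{stable} may be taken in $1+\mathrm M_2(\mathrm M_k(B))$ for some $k$. For every $n\geq k$, its compression to the first $n$ coordinates of each summand is a unitary which conjugates $\rho^{(n)}$ to $\sigma^{(n)}$ within that tolerance.
\end{proof}

We now use $\Zo$ to divide the trace of $\rho^{(n)}$ by $2n$ without changing its K-theory. Truncation of Cuntz pairs goes back to Dadarlat and Eilers \cite{DE}. The transfer of unitary equivalences from $\W$ to $\Zo$ through $i$ and $j$ is taken from \cite{GL,CDS}.

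\begin{thm}\label{exist}
Let $A,B$ be $\KK(X)$-equivalent stable algebras over $X$. Let $\theta\colon A\to B$ be a composite of $X$-full homomorphisms $A\to C\ot\W\to B$, for some algebra $C$ over $X$. Then there is an $\Oi$-equivalence $\Phi\colon A\ot\Zo\to B\ot\Zo\ot\K$ such that
$$\Phi\ot\id_\W\approx\theta\ot s(1,1)\ot\id_\W.$$
\end{thm}

\begin{proof}
Since $\W$ is KK-contractible, $\theta$ has class zero in $\KK(X;A,B)$. By Lemma \ref{models}(3) and the factorization of $\theta$, the map $\theta\ot s(k,t)$ is independent of $k$ up to $\approx$. Denote it by $\theta_t$. Then $\theta_t\oplus\theta_{t'}\approx\theta_{t+t'}$.

Choose a perturbation $\rho$ of $\theta^\infty$ whose class $\kappa$ is invertible, and put $r_n=\rho^{(n)}$. The group $\KK(X;A\ot\W,B\ot\W)$ is zero. So Lemma \ref{trunc}, applied to perturbations of $(\theta\ot\id_\W)^\infty$, gives
\begin{equation}\label{eq-W}
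r_n\ot\id_\W\sim\theta^{\oplus2n}\ot\id_\W.
\end{equation}
Each $s(0,t)$ factors, up to $\approx$, through the fixed map $i\colon\Zo\to\W$. Hence, for any sequence $t_n>0$,
\begin{equation}\label{eq-0}
r_n\ot s(0,t_n)\sim\theta^{\oplus2n}\ot s(0,t_n)\sim\theta_{2nt_n}.
\end{equation}

By Theorem \ref{O-thm}(2), there is an $X$-full isomorphism $\alpha\colon A\ot\Oi\to B\ot\Oi$ of class $\kappa\ot1$. Put $\theta'=\theta\ot\id_\Oi$. Both $\rho\ot\id_\Oi$ and $\mathrm{diag}(\alpha,\theta',\theta',\dots)$ are perturbations of $(\theta')^\infty$ of class $\kappa\ot1=[\alpha]-[\theta']$. By Lemma \ref{trunc} and Theorem \ref{O-thm}(2),
\begin{equation}\label{eq-O}
r_n\ot\id_\Oi\sim\alpha\oplus(\theta')^{\oplus(2n-1)}\sim\alpha.
\end{equation}

Define $\Phi_n=r_n\ot s(1,\frac1{2n})$. For any sequence $m=m(n)>n$, Lemma \ref{models}(2), \eqref{eq-0} and Lemma \ref{trunc} give
\begin{align*}
\Phi_n&\sim\big(r_n\ot s(1,\tfrac1{2m})\big)\oplus\big(r_n\ot s(0,\tfrac1{2n}-\tfrac1{2m})\big)\\
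&\sim\big(r_n\ot s(1,\tfrac1{2m})\big)\oplus\theta_{1-n/m}\\
&\sim\big(r_n\oplus\theta^{\oplus2(m-n)}\big)\ot s(1,\tfrac1{2m})\ \sim\ \Phi_m.
\end{align*}
Thus $(\Phi_n)$ is Cauchy for $d$. Let $\Phi$ be a limit. It is a homomorphism, because the $\Phi_n$ are asymptotically multiplicative. By \eqref{eq-W},
$$\Phi\ot\id_\W\sim\theta^{\oplus2n}\ot s(1,\tfrac1{2n})\ot\id_\W\sim\theta_1\ot\id_\W,$$
which is the required relation. By \eqref{eq-O} and Lemma \ref{models}(3), up to the order of the tensor factors,
$$\Phi\ot\id_\Oi\sim\alpha\ot s(1,\tfrac1{2n})\sim\alpha\ot s(1,1).$$
The last map is an isomorphism onto a full corner. So $\Phi$ is an $\Oi$-equivalence, by Lemma \ref{hered}(1).
\end{proof}

\section{The scale}\label{s-scale}

The next lemma adapts Robert's argument for projectionless algebras \cite{Ro2}. The intertwining which follows it is modelled on \cite{CEI,Ro2}.

\begin{lem}\label{invert}
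Let $A$ be separable and $\Z$-stable, with no non-zero unital quotient, and let $a\in A$ be a strictly positive contraction.
\begin{enumerate}
\item For each $\eps>0$ there is $k$ such that $(k+1)[(a-\eps)_+]\leq k[a]$ in $\mathrm{Cu}(A)$.
\item Every element of $A$ is a limit of invertible elements of $A^\dagger$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Put $g=a(\eps-a)_+$. Modulo the ideal generated by $g$, the spectrum of $a$ misses $(0,\eps)$. That quotient is therefore unital, hence zero. So $g$ is full, and $[(a-\eps)_+]\leq k[g]$ for some $k$. Since $g$ is orthogonal to $(a-\eps)_+$, also $[(a-\eps)_+]+[g]\leq[a]$, and (1) follows.

(2) Keep $\eps$, $g$ and $k$. We first find a nilpotent contraction $z\in\Z$ such that $c=1-z^*z$ satisfies $k[c]\leq[1]$. Let $S_n\in\mathrm M_n$ be the nilpotent shift. In suitable orderings of the standard basis, $S_n\ot1$ and $1\ot S_{n+1}$ are weighted shifts with weights $0$ and $1$, with kernels of dimensions $n+1$ and $n$. Join them by a path of unitary conjugates which matches the orderings, followed by a line segment. This path is a nilpotent contraction $z$ in the dimension drop algebra $\Z_{n,n+1}\subset\Z$, and $1-z^*z$ has rank at most $2n+1$ in every fibre. For large $n$, strict comparison in $\Z$ gives $k[c]\leq[1]$.

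As $\eps$ is arbitrary, it is enough to treat $x$ in the hereditary subalgebra generated by $(a-2\eps)_+$. Write $x=x_1^*x_2$ with $x_1,x_2$ in that subalgebra. Let $e$ be a positive function of $a$ which is $0$ on $[0,\eps]$ and $1$ on $[2\eps,1]$. Then $[e\ot c]\leq k[g\ot c]\leq[g\ot1]$. So there is $w\in(g^{1/2}\ot1)(A\ot\Z)$ with $w^*w$ as close as we wish to $e\ot c$. Put
$$y_l=x_l\ot z+w(x_l\ot1),\quad l=1,2.$$
One has $(x_l\ot1)w=(x_l^*\ot1)w=0$. Hence $y_l^{p+1}=y_l(x_l\ot z)^p$ for all $p$, so $y_l$ is nilpotent. Also
$$y_1^*y_2=x\ot z^*z+(x_1^*\ot1)w^*w(x_2\ot1)$$
is as close as we wish to $x\ot1$. Nilpotent elements are limits of invertible ones, so $x\ot1$ is a limit of invertible elements of $(A\ot\Z)^\dagger$. Finally, $x\mapsto x\ot1$ is a pointwise limit of isomorphisms $A\to A\ot\Z$ \cite[Theorem 2.2]{TW}, which gives (2).
\end{proof}

\begin{prop}\label{scale}
Let $A,B$ be separable, nuclear and $\Z$-stable, with no non-zero unital quotients. Suppose that an isomorphism $A\ot\K\to B\ot\K$ induces $\gamma\colon\T B\to\T A$, and that $\gamma(\Sigma B)=\Sigma A$. Then $\gamma$ is induced by an isomorphism $A\to B$.
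\end{prop}

\begin{proof}
Identify both stabilizations with one algebra $C$, so that $A=\overline{aCa}$ and $B=\overline{bCb}$ for positive contractions $a,b$. The hypothesis says that $\mathrm d_\tau(a)=\mathrm d_\tau(b)$ for all $\tau\in\T C$. By Lemma \ref{invert}(1), for each $\eps>0$ there is $k$ with
$$\mathrm d_\tau((a-\eps)_+)\leq\tfrac k{k+1}\mathrm d_\tau(b),\quad\tau\in\T C.$$
The semigroup $\mathrm{Cu}(C)$ is almost unperforated \cite{Rz}, and its functionals are the $\mathrm d_\tau$ because $C$ is exact. So $(a-\eps)_+\precsim b$ by \cite[Proposition 6.2]{ERS}. Thus $a\precsim b$, and by symmetry $b\precsim a$. In particular, if $f\colon[0,1]\to[0,1]$ is continuous and vanishes near $0$, then $f(b)=|w_0|$ for some $w_0\in\overline{aCb}$.

We claim that for any contraction $v\in\overline{bCa}$ and $\delta>0$ there is a contraction $w\in\overline{aCb}$ with
$$\|wv-|v|\|<\delta,\qquad\||w|v-v\|<\delta,\qquad\||w|b-b\|<\delta.$$
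Choose $w_0$ as above with $|w_0|$ almost a left unit for $v$ and $b$. Then $|w_0v|$ is close to $|v|$. By Lemma \ref{invert}(2), $w_0v\in A$ is as close as we wish to an invertible element of $A^\dagger$. If $u$ is the unitary part of that element, then $w=u^*w_0$ satisfies the claim.

Apply the claim and its symmetric version alternately, with summable tolerances. This yields contractions $v_1,w_1,v_2,w_2,\dots$ such that consecutive terms of
$$v_{n+1}a,\quad v_{n+1}|v_n|a,\quad v_{n+1}w_nv_na,\quad|w_n|v_na,\quad v_na$$
differ by amounts summable in $n$. Hence $(v_n)$ converges pointwise on the Hilbert module $\overline{aC}$. Likewise $(w_n)$ converges pointwise on $\overline{bC}$. The limits are mutually inverse contractive module maps, so $V=\lim v_n$ is a unitary $\overline{aC}\to\overline{bC}$. Then $\mathrm{Ad}(V)\colon A\to B$ is an isomorphism. It preserves each $\tau\in\T C$, since $Vx^{1/2}\in C$ for $x\in A_+$.
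\end{proof}

\section{Classification}

\subsection{Rigidity theorem}

\begin{lem}\label{O-equiv}
An $X$-full homomorphism $\phi\colon A\to B$ of algebras over $X$ which restricts to a KK-equivalence $A(U)\to B(U)$ for every $U$ is an $\Oi$-equivalence.
\end{lem}

\begin{proof}
By Theorem \ref{O-thm}(1), the $X$-full map $\phi\ot\id_{\Oi\ot\K}$ has invertible class. By Theorem \ref{O-thm}(2), it is approximately unitarily equivalent to an isomorphism with that class.
\end{proof}

\begin{thm}\label{rigid}
Let $\phi\colon A\to B$ be a homomorphism of separable nuclear C*-algebras such that
\begin{enumerate}
\item the induced map $\T B\to\T A$ is an isomorphism, and
\item $\phi^{-1}(J)\to J$ is a KK-equivalence for every ideal $J$ of $B$.
\end{enumerate}
Then $\phi\ot\id_{\Z\ot\K}$ is an approximate isomorphism. If $\phi$ is non-degenerate, so is $\phi\ot\id_\Z$.
\end{thm}

\begin{proof}
By (1) and Theorem \ref{W-thm}, $\phi$ is a $\W$-equivalence. By (1) it is also $X$-full, for the induced identification of primitive ideal spaces. So it is an $\Oi$-equivalence by Lemma \ref{O-equiv}. Apply Theorem \ref{reduction}.
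\end{proof}

\begin{rem}
If all ideals of $A$ and $B$ satisfy the UCT, then (2) only asks for isomorphisms on K-theory. In that case (1) and (2) are also necessary, since approximately unitarily equivalent maps agree on traces and on the K-theory of ideals.
\end{rem}

\subsection{Classification theorems}

\begin{thm}\label{clas-Z0}
Let $A,B$ be separable nuclear C*-algebras and let $\gamma\colon\T B\to\T A$ be an isomorphism of topological cones. Use $\gamma$ to regard $A$ and $B$ as algebras over one space $X$.
\begin{enumerate}
\item $\gamma$ is induced by an isomorphism $A\ot\Zo\ot\K\to B\ot\Zo\ot\K$ if and only if $A$ and $B$ are $\KK(X)$-equivalent.
\item $\gamma$ is induced by an isomorphism $A\ot\Zo\to B\ot\Zo$ if and only if, in addition, $\gamma(\Sigma B)=\Sigma A$.
\end{enumerate}
\end{thm}

\begin{proof}
The conditions are necessary, because an isomorphism inducing $\gamma$ is $X$-full and $\Zo$ is KK-equivalent to $\mathbb C$.

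Conversely, suppose $A$ and $B$ are $\KK(X)$-equivalent. Then so are $A_1=A\ot\Zo\ot\K$ and $B_1=B\ot\Zo\ot\K$. Let $\beta$ be an isomorphism inducing $\gamma$ as in Theorem \ref{W-thm}, and let $\theta$ be the composite
$$A_1\xrightarrow{\id\ot i\ot\id}A\ot\W\ot\K\xrightarrow{\ \beta\ }B\ot\W\ot\K\xrightarrow{\id\ot j\ot\id}B_1.$$
All three maps are $X$-full $\W$-equivalences, and $\theta$ induces $\gamma$. Theorem \ref{exist} gives an $\Oi$-equivalence $\Phi\colon A_1\ot\Zo\to B_1\ot\Zo\ot\K$ with $\Phi\ot\id_\W\approx\theta\ot s(1,1)\ot\id_\W$. This relation shows that $\Phi$ is a $\W$-equivalence and induces $\gamma$. By Theorem \ref{reduction}, $\Phi\ot\id_{\Z\ot\K}$ is approximately unitarily equivalent to an isomorphism, which again induces $\gamma$. Since $\Zo\ot\Zo\ot\Z\cong\Zo$, this proves (1).

Every quotient of $A\ot\Zo$ has the form $(A/I)\ot\Zo$, so it is zero or non-unital. The same holds for $B$. Thus (2) follows from Proposition \ref{scale}.
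\end{proof}

\begin{thm}\label{clas-W}
Let $A,B$ be separable, nuclear and $\Z$-stable.
\begin{enumerate}
\item $A\ot\K\cong A\ot\W\ot\K$ if and only if all ideals of $A$ are KK-contractible. Also, $A\cong A\ot\W$ if and only if, in addition, $A$ has no non-zero unital quotient.
\item Suppose all ideals of $A$ and $B$ are KK-contractible. Then each cone isomorphism $\gamma\colon\T B\to\T A$ is induced by an isomorphism $A\ot\K\to B\ot\K$. It is induced by an isomorphism $A\to B$ if both algebras are unital, or if neither has a non-zero unital quotient and $\gamma(\Sigma B)=\Sigma A$.
\end{enumerate}
\end{thm}

\begin{proof}
(1) The ideals $I\ot\W$ of $A\ot\W$ are KK-contractible, and its non-zero quotients are non-unital. This gives necessity.

Conversely, with $\iota$ as in Lemma \ref{D}, consider
$$\phi=\id_A\ot\iota|_\W\colon A\ot\W\to A\ot\Z.$$
It induces the identity of $\T A$, and it is a $\W$-equivalence because $\iota|_\W$ is one. Each restriction $I\ot\W\to I\ot\Z$ is a map between KK-contractible algebras, hence a KK-equivalence. By Lemma \ref{O-equiv} and Theorem \ref{reduction}, $\phi$ is a $\Z$-equivalence. Since $A$ and $\W$ are $\Z$-stable, we obtain an isomorphism $A\ot\W\ot\K\cong A\ot\K$ inducing the identity of $\T A$. The second assertion now follows from Proposition \ref{scale}.

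(2) The stable isomorphism comes from the proof of (1) and Theorem \ref{W-thm}. If there are no unital quotients, apply Proposition \ref{scale}.

Suppose $A$ and $B$ are unital. As $\mathrm K_0(A)=0$, one has $(n+1)[1_A]=n[1_A]$ in $\mathrm{Cu}(A)$ for some $n$. Hence $(n+1)\cdot2[1_A]\leq n[1_A]$, and $1_A$ is properly infinite by almost unperforation. The same holds for $1_B$. The two units are thus full properly infinite projections of $A\ot\K\cong B\ot\K$ with the same $\mathrm K_0$-class. By \cite{Cu} they are Murray--von Neumann equivalent, and conjugation by the partial isometry gives the isomorphism.
\end{proof}

\begin{rem}\label{rem-dim}
If all ideals of a separable nuclear algebra are KK-contractible, then so are all subquotients, and no non-zero subquotient is elementary. For such algebras, finite nuclear dimension is equivalent to $\Z$-stability by \cite{OA2}. So Theorem \ref{clas-W}(2) may be stated with finite nuclear dimension, as in \cite{EN}.

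The hypothesis on ideals cannot be weakened to KK-contractibility of the algebra. Indeed, $\mathrm C_0(0,1]\ot\Zo$ and $\mathrm C_0(0,1]\ot\W$ are contractible and have the same scaled trace cone, but their simple quotients have different K-theory. Note also that non-unital algebras with a non-zero unital quotient are classified here only up to stable isomorphism.
\end{rem}

\subsection{An example}

The following example shows that $\Zo$ cannot be replaced by $\Z$ in Theorem \ref{clas-Z0}, even if the pairings are added to the invariant. It also shows that Theorem \ref{rigid} needs the homomorphism. The obstruction is a determinant. That algebraic $\mathrm K_1$ can distinguish non-simple algebras with the same K-theory and traces was shown by Gong, Jiang and Li \cite{GJL}.

\begin{prop}\label{example}
There are unital $\Z$-stable algebras $B_+,B_-$ over a space $X$ such that
\begin{enumerate}
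\item all subquotients of $B_\pm$ satisfy the UCT;
\item there are an isomorphism $\gamma$ of their scaled trace cones over $X$ and an invertible $\kappa\in\KK(X;B_+,B_-)$ which, on every subquotient, intertwine the pairings of $\mathrm K_0$ with densely finite traces;
\item $B_+\ot\K\not\cong B_-\ot\K$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $u\in\Z$ be a unitary whose spectral distribution is Haar measure on the circle $\mathbb T$. Put
$$v_\pm=((\pm1)^nu)_n\in\ell^\infty(\Z),\qquad A_\pm=c_0(\Z)+\mathrm C^*(v_\pm),\qquad B_\pm=A_\pm\ot\Z.$$
Then $A_\pm/c_0(\Z)=\mathrm C(\mathbb T)$, which gives nuclearity and (1). Both primitive ideal spaces are $X=\mathbb N\sqcup\mathbb T$. The open sets are the $S\sqcup V$ with $V$ open in $\mathbb T$, and with $S$ cofinite if $V\neq\emptyset$.

Let $E$ be $Q$ or $\Oi$. In $\Z\ot E\cong E$, the unitaries $u\ot1$ and $-u\ot1$ are approximately unitarily equivalent: both have full spectrum and trivial $\mathrm K_1$-class, and for $E=Q$ they have the same distribution. Choose unitaries $w_n\in\Z\ot E$ with $\|w_n(u\ot1)w_n^*-(-1)^nu\ot1\|\to0$. Conjugation by $(w_n)$ is an isomorphism $A_+\ot E\to A_-\ot E$ over $X$. The case $E=Q$ gives $\gamma$, and the case $E=\Oi$ gives $\kappa$.

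A subquotient of $A_\pm$ has one of two forms. It may be the direct sum of finitely many copies of $\Z$ and an algebra $\mathrm C_0(Y)$, with $Y\subset\mathbb T$ locally closed. Otherwise it is an extension of $\mathrm C_0(V)$, with $V\subset\mathbb T$ open, by a direct sum of copies of $\Z$, and it is unital if $V=\mathbb T$. In either case $\mathrm K_0$ is generated by central projections. A central projection is determined by its support in $X$, so both isomorphisms carry it to the central projection with the same support. This proves (2).

Let $\Delta\colon\U(1+\Z\ot\K)\to\mathbb R/\mathbb Z$ be the de la Harpe--Skandalis determinant \cite{HS}. It is continuous. It is invariant under automorphisms of $\Z\ot\K$, since these preserve the trace. Regarding unitaries of $\Z$ as lying in a corner, one has $\Delta(-u)=\Delta(u)+\frac12$.

The minimal non-zero ideals of $B_\pm\ot\K$ are the direct summands indexed by $\mathbb N$, each a copy of $\Z\ot\Z\ot\K\cong\Z\ot\K$. Let $\pi_n$ be the projection onto the $n$th one. For $x\in B_+\ot\K$, the sequence $(\pi_n(x))$ converges in norm. So $(\Delta(\pi_n(v)))$ converges for every $v\in\U(1+B_+\ot\K)$. An isomorphism permutes the minimal ideals, so this convergence would then hold for $B_-\ot\K$ as well. It fails for $v_-$, whose determinants alternate between $\Delta(u)$ and $\Delta(u)+\frac12$. This proves (3).
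\end{proof}

\end{document}
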